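\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathrm e}
\newcommand{\dd}{\mathrm d}
\newcommand{\cT}{\mathcal T}
\newcommand{\bb}{\mathbf b}
\newcommand{\bv}{\mathbf v}
\newcommand{\se}{\mathsf e}
\newcommand{\st}{\mathsf t}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\mtwo}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\spec}{Spec}
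\DeclareMathOperator{\diag}{diag}

\title{\textbf{Edge universality for non-Hermitian polynomials\\ in Gaussian random matrices}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine the local eigenvalue statistics at the spectral edge of an arbitrary noncomposite polynomial in independent GUE matrices or, equivalently, in independent complex Ginibre matrices and their adjoints. The results hold outside an explicit exceptional set, which is finite unless the eigenvalues are symmetric about a line. At all but finitely many of the remaining boundary points the Brown measure jumps along an analytic curve, and the correlation functions converge to those of the Ginibre edge. The singular points have the types found by Alt and Kr\"uger for deformed circular elements. There the correlation functions converge on the scale $N^{-1/4}$ to an explicit family with one real parameter, and all singularities of order at least two give the same limit. The results extend to irreducible Gaussian matrix pencils, including deformed matrices with a block variance profile.
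\end{abstract}

\tableofcontents

\section{Introduction}

The eigenvalues of a complex Ginibre matrix of size $N$ fill the unit disk. Near its boundary, on the scale $N^{-1/2}$, they converge to the determinantal point process with kernel
\begin{equation}\label{eq:kernel}
K(z,w)=\frac1{2\pi}\operatorname{erfc}\Big(\frac{z+\bar w}{\sqrt2}\Big)\,\ee^{z\bar w-|z|^2/2-|w|^2/2},
\end{equation}
see \cite{FH,BS}. This process is the non-Hermitian counterpart of the Airy process. In this paper we show that it governs the edge of polynomials in several Gaussian matrices.

For such polynomials the global eigenvalue distribution has been identified only recently. Belinschi, \'Sniady and Speicher \cite{BSS} conjectured that it converges to the Brown measure of the same polynomial in free variables. For Ginibre polynomials without adjoints this was proved in degree two in \cite{CGH} and in all degrees in \cite{Han1}. Collins, Kitagawa, Miyagawa, Yuan and Zhong \cite{CKMYZ} proved it for all GUE polynomials, and Han \cite{Han2} treated non-Gaussian entries. In \cite{CKMYZ} it is also shown that the support of the Brown measure is the whole spectrum, and that the measure is absolutely continuous for circular polynomials without adjoints.

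The shape of a Brown measure near its edge is understood for deformed circular elements. Erd\H os and Ji \cite{EJ} showed that the density either jumps or vanishes quadratically. Alt and Kr\"uger \cite{AK} allowed a variance profile and classified the points where the density vanishes. They found infinitely many singularity types and conjectured that each type corresponds to a specific universality class of local statistics.

Local edge statistics are known for particular models. These include the elliptic Ginibre ensemble \cite{LR}, products of independent matrices \cite{AB,KOV}, matrices with i.i.d.\ entries \cite{CES}, and their additive deformations \cite{LZ1,CCEJ}. At singular points, Liu and Zhang \cite{LZ2} found new statistics for normal deformations of the Ginibre ensemble, and Cipolloni, Erd\H os and Ji \cite{CEJ} proved their universality. These works rely on exact formulas or on a comparison with an exactly solvable model having the same structure. A general polynomial has no known eigenvalue density, and its linearization has no i.i.d.\ Gaussian component. For \emph{self-adjoint} noncomposite polynomials, bulk universality was proved very recently by Guionnet, Huang and Wang \cite{GHW}. We know of no earlier result on the local edge statistics of general non-Hermitian polynomials.

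We first extend the classification of edge points in \cite{AK} to all noncomposite polynomials. We then compute the limit of every correlation function at every edge point outside the exceptional set. Regular points give \eqref{eq:kernel}. At a singular point the limit depends only on the eccentricity of a Hessian. This answers the question of \cite{AK} for Gaussian polynomials and for Gaussian block variance profiles. The singularity types of order at least two all belong to one class, whereas a type of order one splits into a continuum of classes. For normal deformations of i.i.d.\ matrices this picture is already contained in \cite{LZ2,CEJ}. Our proofs use Gaussianity, and we make no claim about the bulk or about the exceptional set.

\paragraph{Proof ideas:} We replace $P-\zeta$ by an irreducible linear pencil. As in \cite{GHW}, irreducibility comes from the free Bertini theorem \cite{Vol} and from \cite{HKV}. The only further obstruction is that the pencil may be equivalent to its adjoint. A condition excluding such intertwiners also appears in \cite{CKMYZ}. We show that it forces the quartic coefficient $\kappa$ of the Dyson action at the edge to be nonzero. This one inequality gives the shape of the Brown measure, and it enters each of the following three steps.

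The $k$-point function counts $k$-dimensional invariant subspaces, and we compute it by a Kac--Rice formula with a $k\times k$ matrix as spectral parameter. This is a version of the partial Schur decomposition used in \cite{EKS,LZ2,MO}. First, strong convergence \cite{HT} and a factorisation on Fock space, in the spirit of \cite{Leh}, confine the Gram matrix of the eigenvectors to a small neighbourhood of one point. Second, we write the expected Jacobian as an integral over a unitary group of fixed size. This is a form of fermionic bosonisation \cite{LSZ}, for which we give a direct proof. We show that, once the pencil is suitably balanced, the modulus of the exponential factor in the integrand has a unique global maximum, so no contour has to be deformed. Third, we apply Laplace's method to both integrals. All constants that depend on the polynomial cancel against the Jacobian.

\section{Main results}

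Let $X=(X_1,\dots,X_n)$ be independent $N\times N$ GUE matrices with entries of variance $1/N$. Let $s=(s_1,\dots,s_n)$ be free standard semicircular elements with trace $\tau$. Since $(X_1+\ii X_2)/\sqrt2$ is a complex Ginibre matrix, this setting includes all polynomials in Ginibre matrices and their adjoints.

We fix a nonconstant $P\in\C\langle x_1,\dots,x_n\rangle$ which is \emph{noncomposite}, i.e.\ not of the form $f(P_1)$ with $f\in\C[t]$ and $\deg f\ge2$. Every nonconstant polynomial is a univariate polynomial of a noncomposite one. The Brown measure of $P(s)$ is $\sigma=\frac1{2\pi}\Delta_\zeta\,\tau(\log|P(s)-\zeta|)$.

The \emph{exceptional set} $\mathcal E$ consists of $P(0)$ and of all $\zeta\ne P(0)$ with one of the following properties.
\begin{enumerate}[label=(\alph*)]
\item $P-\zeta$ is a product of two nonconstant polynomials.
\item $\det\frac{\zeta-P(Y)}{\zeta-P(0)}$ is real for all tuples $Y$ of Hermitian matrices of all sizes.
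\end{enumerate}
By Lemma~\ref{lem:lin} below, $\mathcal E$ is either finite or the union of a finite set and a line. In the second case the eigenvalues of $P(X)$ are always symmetric about this line, as happens for self-adjoint $P$. For Ginibre polynomials without adjoints $\mathcal E$ is finite, since a nonconstant holomorphic function is not real.

\begin{definition}[Edge points]
A point $\zeta_0\in\spec P(s)\setminus\mathcal E$ is an \emph{edge point} if the singular value density of $P(s)-\zeta_0$ vanishes at zero, i.e.\ if $\eta\,\tau\big((|P(s)-\zeta_0|^2+\eta^2)^{-1}\big)\to0$ as $\eta\downarrow0$.
\end{definition}

\begin{theorem}[Brown measure near the edge]\label{thm:brown}
Every boundary point of $\spec P(s)$ outside $\mathcal E$ is an edge point. In a neighbourhood of an edge point $\zeta_0$ there is a real analytic function $\beta$ with $\beta(\zeta_0)=0$ and the following properties.
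\begin{enumerate}[label=(\roman*)]
\item The spectrum is $\{\beta\le0\}$, and $\sigma$ has the density $\frac1{2\pi}\,\partial\bar\partial(\beta^2)\,\mathbf 1(\beta<0)$.
\item If $\partial\beta(\zeta_0)=0$, then $\partial\bar\partial\beta(\zeta_0)<0$. In suitable real analytic coordinates, $-\beta$ then equals $x^2$ or $x^2\pm y^K$ for some $K\ge2$.
\end{enumerate}
Only finitely many boundary points of $\spec P(s)$ outside $\mathcal E$ satisfy $\partial\beta=0$.
\end{theorem}

The proof is given in Section~\ref{sec:brown}. Following \cite{AK}, we call $\zeta_0$ \emph{regular} if $\partial\beta(\zeta_0)\ne0$ and \emph{singular} otherwise. Singular edge points may lie in the interior of the spectrum. We define a scale $\lambda=\lambda_N\in\C$ and a polynomial $\se$ as follows. At a regular point,
\begin{equation}\label{eq:reg}
\lambda:=\frac1{\sqrt N\,\partial\beta(\zeta_0)},\qquad \se(z,\bar w):=-(z+\bar w).
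\end{equation}
Thus $\lambda$ is an outer normal, and $\pi N|\lambda|^2$ is the inverse of the jump of the density. At a singular point we choose $\lambda$ with $\lambda^2\partial^2\beta(\zeta_0)\le0$ and
\begin{equation}\label{eq:sing}
|\lambda|^{-2}=\sqrt N\,|\partial\bar\partial\beta(\zeta_0)|,\qquad
\se(z,\bar w):=z\bar w+\alpha(z^2+\bar w^2),\qquad
\alpha:=\frac{|\partial^2\beta(\zeta_0)|}{2|\partial\bar\partial\beta(\zeta_0)|}.
\end{equation}
In both cases $-\sqrt N\beta(\zeta_0+\lambda z)\to\se(z,\bar z)$. For $z\in\C^k$ we set
\begin{equation}\label{eq:limit}
p^{(k)}(z):=\frac{\prod_{j<l}|z_j-z_l|^2}{2^{k/2}\pi^{k+3k^2/2}}\iint
\mathsf d(T,\Theta)\exp\Big(-\tfrac12\Tr\se(T,T^*)^2+\sum_{j,l}\se(z_j,\bar z_l)|\Theta_{jl}|^2-\tfrac12\Tr(\Theta\Theta^*)^2\Big)\dd\Theta\,\dd T .
\end{equation}
Here $\Theta\in M_k:=\C^{k\times k}$, and $T$ runs over the lower triangular matrices with diagonal $z$. In $\se(T,T^*)$ the factor $T$ stands to the left of $T^*$. At a regular point $\mathsf d:=1$. At a singular point
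\[
\mathsf d(T,\Theta):=\det\mtwo{\mathsf N}{-\Theta}{\Theta^*}{\mathsf N^*},\qquad
\mathsf N\gamma:=\alpha\big(\diag(z)\gamma+\gamma T\big)+\gamma T^*,
\]
where the determinant is taken on $M_k\oplus M_k$ and $\Theta$ acts by left multiplication.

\begin{theorem}[Edge universality]\label{thm:main}
Let $\zeta_0$ be an edge point and let $\zeta_1,\dots,\zeta_N$ be the eigenvalues of $P(X)$. For every $k\ge1$ and every symmetric $f\in C_c(\C^k)$,
\[
\lim_{N\to\infty}\E\sum_{j_1,\dots,j_k\ \mathrm{distinct}}f\Big(\frac{\zeta_{j_1}-\zeta_0}\lambda,\dots,\frac{\zeta_{j_k}-\zeta_0}\lambda\Big)=\int_{\C^k}f(z)\,p^{(k)}(z)\,\dd z .
\]
At a regular point the right-hand side equals $\int f(z)\det\big(K(z_j,z_l)\big)_{j,l=1}^k\dd z$, with $K$ from \eqref{eq:kernel}. At a singular point it depends on $P$ and $\zeta_0$ only through $\alpha$.
\end{theorem}

The proof is completed at the end of Section~\ref{sec:local}.

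\begin{remark}[Singularity types and universality classes]
At a singular point $\se(z,\bar z)=(1+2\alpha)(\re z)^2+(1-2\alpha)(\im z)^2$. Hence $\alpha<\frac12$ gives the type $x^2+y^2$, and $\alpha>\frac12$ gives the type $x^2-y^2$. All other types have $\alpha=\frac12$. The one-point function is
\[
p^{(1)}(z)=\frac1{\pi\sqrt{2\pi}}\int_0^\infty\big(|\bar z+2\alpha z|^2+u\big)\,\ee^{-(u-\se(z,\bar z))^2/2}\,\dd u .
\]
Its value at zero does not depend on $\alpha$, and $\partial\bar\partial p^{(1)}(0)=(1+2\alpha^2)/\pi$. So different values of $\alpha$ give different statistics, even after rotations and dilations.
\end{remark}

Both theorems follow from a result on pencils $L=A_0+\sum_{i=1}^nA_ix_i$ with $A_i\in M_m$. We write $L^*=A_0^*+\sum A_i^*x_i$, and call $L$ and $gLg'$ \emph{equivalent} for $g,g'\in GL_m$. A tuple of matrices is \emph{irreducible} if it is nonzero and has no nontrivial common invariant subspace. Let $L_\zeta$ be a family of pencils whose coefficients are rational in $\zeta$ with no pole at $\zeta_0$. We impose the following conditions on $L=L_{\zeta_0}$ and $\dot L=\partial_\zeta L_\zeta|_{\zeta_0}$.
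\begin{enumerate}[label=\textbf{A\arabic*}]
\item\label{A1} \emph{Irreducibility:} $A_0$ is invertible and the tuple $(A_0^{-1}A_i)_{i\ge1}$ is irreducible.
\item\label{A2} \emph{No hidden self-adjointness:} $L$ is not equivalent to $L^*$.
\item\label{A3} \emph{Transversality:} $\dot L$ is not of the form $CL+LC'$ with $C,C'\in M_m$.
\end{enumerate}

\begin{remark}\label{rmk:check}
Condition \ref{A2} holds if $\det L(Y)/\det L(0)$ is not real for some Hermitian tuple $Y$. Condition \ref{A3} holds if, for matrices $Y$ of some fixed size, $\partial_\zeta\log\det L_\zeta(Y)|_{\zeta_0}$ is not constant in $Y$.
\end{remark}

\begin{theorem}[Pencils]\label{thm:pencil}
Assume \ref{A1}--\ref{A3}. Suppose that $L(s)$ is not invertible and that its singular value density vanishes at zero. Then Theorem~\ref{thm:brown}\,(i),\,(ii) and Theorem~\ref{thm:main} hold at $\zeta_0$ with the following replacements. The spectrum is the set where $L_\zeta(s)$ is not invertible, the eigenvalues are the zeros of $\det L_\zeta(X)$, and
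\[
\sigma:=\tfrac1{2\pi}\Delta U,\qquad U(\zeta):=(\Tr\otimes\tau)\log|L_\zeta(s)| .
\]
\end{theorem}

\subsection{Notations}

We write $\|\cdot\|$ for the Hilbert--Schmidt norm. Lebesgue measures on spaces of matrices refer to this norm. For a matrix $R$ we put $\re R=(R+R^*)/2$, $\im R=(R-R^*)/2\ii$ and $R^{-*}=(R^*)^{-1}$. The partial trace over the first factor of $M_m\otimes M_k$ is $\Tr_m$, and linear maps on $M_m$ act on $M_m\otimes M_k$ through this factor. Sums over $i$ run from $1$ to $n$. For a submersion $F$, the Leray measure on $\{F=0\}$ is denoted by $\delta(F)$. The constants $c,C>0$ and those hidden in $\lesssim$, $\sim$ and $O(\cdot)$ do not depend on $N$.

\section{Examples}

\begin{example}[A product of two GUE matrices]
For $P=x_1x_2$ the exceptional set is the real line, and the Brown measure has density $1/(2\pi|\zeta|)$ on the unit disk. Theorem~\ref{thm:main} gives the Ginibre edge process at every $\zeta_0\neq\pm1$ on the unit circle, with $\lambda=\zeta_0\sqrt{2/N}$.
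\end{example}

\begin{example}[A polynomial with adjoints]
Let $G$ be a Ginibre matrix. The polynomial $G^2+G^*$, whose Brown measure is computed in \cite{CKMYZ}, is noncomposite. Its values at scalars do not lie on a line, so $\mathcal E$ is finite. Hence it has Ginibre edge statistics at all but finitely many boundary points.
\end{example}

\begin{example}[Block variance profiles]
Let $G_{xy}$, $1\le x,y\le m$, be independent Ginibre matrices and let $a\in\C^m$. Let $(s_{xy})$ be an irreducible nonnegative matrix with positive diagonal. Consider the block matrix $(a_x\delta_{xy}+\sqrt{s_{xy}}\,G_{xy})_{x,y}$, which is the Gaussian model of \cite{AK} on a finite uniform probability space. The associated pencil satisfies \ref{A1} for $\zeta\notin\{a_x\}$. It satisfies \ref{A2} and \ref{A3} by Remark~\ref{rmk:check}, as one sees by taking a single nonzero scalar entry $G_{xx}$. The edge is the set where the matrix $(|a_x-\zeta|^{-2}s_{xy})$ has spectral radius one.

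For $s_{xy}=w_y$ this radius is $\sum_xw_x|a_x-\zeta|^{-2}$. It is shown in \cite{AK} that such functions realise every singularity type of finite order. Equal weights at the points $\pm\ee^{\pm\ii\vartheta}$ give $\alpha=|\cos2\vartheta|$ at $\zeta_0=0$.
\end{example}

\section{Linearization and the exceptional set}

After a shift we assume $P(0)=0$. There are strictly upper triangular $\mathsf n_i\in M_m$ and vectors $u_i,u_0\in\C^m$ with
\[
P=u_0^T\Big(1-\sum\mathsf n_ix_i\Big)^{-1}\sum u_ix_i .
\]
Passing to a subquotient, we may assume that this realisation is minimal. This means that no proper $\mathsf n$-invariant subspace contains $u_1,\dots,u_n$, and that no nonzero one lies in $\ker u_0^T$. For $\zeta\ne0$ set
\[
L_\zeta:=1-\sum\big(\mathsf n_i+\zeta^{-1}u_iu_0^T\big)x_i .
\]
Take both Schur complements of $\mtwo{1}{u_0^T/\zeta}{\sum u_ix_i}{1-\sum\mathsf n_ix_i}$. They show that $1\oplus L_\zeta$ and $(1-P/\zeta)\oplus1_m$ differ by multiplication with unipotent triangular matrices of polynomials. Hence
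\[
\det L_\zeta(Y)=\det(1-P(Y)/\zeta),\qquad U(\zeta)=\tau(\log|P(s)-\zeta|)-\log|\zeta| .
\]
Moreover, $L_\zeta(s)$ and $P(s)-\zeta$ are invertible at the same points. Their singular value densities at zero vanish at the same points too, because invertible factors change singular values only by bounded factors.

\begin{lemma}\label{lem:lin}
The set $\mathcal E$ is finite or the union of a finite set and a line. Outside $\mathcal E$ the family $L_\zeta$ satisfies \ref{A1}--\ref{A3}.
\end{lemma}

\begin{proof}
We use two published results. If $P$ is noncomposite, then $P-\zeta$ factors for only finitely many $\zeta$ \cite[Theorem~A]{Vol}. If a nonconstant polynomial does not factor, then its determinant on generic matrices of any large size is an irreducible polynomial \cite[Theorem~2.9]{HKV}.

Let $P_{\rm top}$ be the homogeneous part of $P$ of top degree. For every large $N$ there is a Hermitian tuple $Y$ of size $N$ with $\det P_{\rm top}(Y)\neq0$. The leading coefficient of $t\mapsto\det L_\zeta(tY)$ is $(-\zeta)^{-N}\det P_{\rm top}(Y)$. If $\zeta$ and $\zeta'$ both satisfy (b), then $(\zeta/\zeta')^N$ is real for all large $N$, so $\zeta/\zeta'$ is real. On a line through zero, (b) is a system of polynomial equations in $1/\zeta$. It therefore holds at finitely many points or everywhere. This proves the first claim.

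By Remark~\ref{rmk:check}, \ref{A2} holds outside $\mathcal E$. The function $\partial_\zeta\log\det L_\zeta(tY)$ vanishes at $t=0$ and tends to $-N/\zeta$ as $t\to\infty$. This gives \ref{A3}.

For \ref{A1} put $F_i=\mathsf n_i+\zeta^{-1}u_iu_0^T$. Suppose that $F_iv=0$ for all $i$ and some $v\ne0$. If $u_0^Tv=0$, then $\mathsf n_iv=0$, which contradicts minimality. Otherwise all $u_i$ lie in the proper invariant subspace $\sum\operatorname{ran}\mathsf n_i$, again a contradiction. Suppose next that $w^TF_i=0$ for all $i$. The first basis vector $e$ satisfies $\mathsf n_ie=0$, and hence $u_0^Te\ne0$. So $w^TF_ie=0$ gives $w^Tu_i=0$, then $w^T\mathsf n_i=0$, and then $w=0$.

Thus, if $F$ had a nontrivial invariant subspace, neither the restriction nor the quotient would be jointly nilpotent. Each would contain a word with nonzero trace. Expanding $\log\det$, we see that each would contribute a nonconstant factor to $\det L_\zeta(Y)$ for all large sizes. Then $P-\zeta$ would factor.
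\end{proof}

It remains to prove Theorem~\ref{thm:pencil} and the first and last sentences of Theorem~\ref{thm:brown}.

\section{The Dyson equation and its solution}

\subsection{Tuples of matrices}

For a tuple $F$ let $\varrho(F)$ be the spectral radius of $R\mapsto\sum F_iRF_i^*$. It is unchanged by similarities and by taking adjoints. If $F$ is irreducible, then $\varrho(F)$ is a simple eigenvalue of this map and of its adjoint, with positive definite eigenvectors \cite{EH}.

Put $a_i=A_0^{-1}A_i$ and $a_i^\dagger=A_0^{-*}A_i^*$. By Schur's lemma, \ref{A1} and \ref{A2} say that $a$ and $a^\dagger$ are irreducible and have no nonzero intertwiner. Both conditions are open. We call
\begin{equation}\label{eq:red}
y^{-1}+\sum A_iyA_i=A_0
\end{equation}
the \emph{reduced Dyson equation}. For a solution $y$ and $t_i:=yA_i$ we have
\begin{equation}\label{eq:jou}
yL=1+\sum t_i^2+\sum t_ix_i,\qquad a_i=\Big(1+\sum t_j^2\Big)^{-1}t_i .
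\end{equation}
Hence \emph{invariant subspaces and intertwiners of the tuples $t$ are also invariant subspaces and intertwiners of the tuples $a$}. This holds for pencils of any size with invertible $A_0$. Under \ref{A1} the tuple $t$ is therefore irreducible. We call $y$ \emph{admissible} if $\varrho(t)\le1$, and we write
\[
S[R]:=\sum t_iRt_i^*,\qquad S^*[R]:=\sum t_i^*Rt_i,\qquad \cT[R]:=\sum t_iRt_i .
\]
If $y$ is admissible for $L$, then $y^*$ is admissible for $L^*$, because $y^*A_i^*=(y^{-1}t_iy)^*$.

Part (i) of the next lemma is a Schwarz inequality familiar from finitely correlated states, cf.\ \cite{FNW}.

\begin{lemma}\label{lem:schwarz}
\begin{enumerate}[label=(\roman*)]
\item Let $w,w'>0$ satisfy $\sum F_i^*wF_i\le w$ and $\sum F_i'w'F_i'^*\le w'$. If $R=\sum F_iRF_i'^*$, then $C=Rw'^{-1}$ satisfies $F_iC=CF_i'$.
\item Let $w>0$ satisfy $\sum F_iwF_i^*=\sum F_i^*wF_i=w$, and put $R'=\sum F_iRF_i$. Then $\|R'\|\le\|R\|$. If equality holds, then $C=Rw^{-1}$ and $C'=R'w^{-1}$ satisfy $F_iC=C'F_i^*$ and $CF_i=F_i^*C'$.
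\end{enumerate}
\end{lemma}

\begin{proof}
(i) Expanding the square gives
\[
\sum\|w^{1/2}(F_iC-CF_i')w'^{1/2}\|^2\le2\Tr(C^*wCw')-2\re\Tr\Big(C^*w\sum F_iRF_i'^*\Big)=0 .
\]
(ii) Put $\wh F_i=\mtwo0{F_i}{F_i^*}0$. The map $\wh R\mapsto\sum\wh F_i\wh R\wh F_i$ is self-adjoint, preserves positivity and fixes $w\oplus w$. So it has norm one, and $R\mapsto R'$ is one of its blocks. If $\|R'\|=\|R\|$, then $\sum F_i^*R'F_i^*=R$, so $\mtwo0{R'}R0$ is a fixed point. Now apply (i).
\end{proof}

\subsection{Bounds on the solution}

For $0\le i\le n$ let $H_i=\mtwo0{A_i}{A_i^*}0$, and put $\Sigma[R]=\sum_{i\ge1}H_iRH_i$. For $\eta>0$ define
\[
M=M(L,\eta):=(\mathrm{id}\otimes\tau)\mtwo{-\ii\eta}{L(s)}{L(s)^*}{-\ii\eta}^{-1}=\mtwo{\ii v_1}{y^*}{y}{\ii v_2}.
\]
Here $v_1,v_2>0$, and $\Tr v_1=\Tr v_2=\eta(\Tr\otimes\tau)(|L(s)|^2+\eta^2)^{-1}$. The matrix $M$ solves the Dyson equation \cite[Chapter~9]{MS}
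\begin{equation}\label{eq:mde}
M^{-1}+\Sigma[M]=H_0-\ii\eta .
\end{equation}
We also use the known identity \cite{Kar,CKMYZ}
\begin{equation}\label{eq:action}
(\Tr\otimes\tau)\log(|L(s)|^2+\eta^2)=\tfrac12\Tr(M\Sigma[M])-\log|\det M| .
\end{equation}
Indeed, by \eqref{eq:mde} both sides have the $\eta$-derivative $-\ii\Tr M$, and both equal $2m\log\eta+o(1)$ as $\eta\to\infty$.

\begin{lemma}\label{lem:bound}
The matrices $M$ and $M^{-1}$ are bounded uniformly for $\eta\in(0,1]$ and for $L$ in a compact set of pencils satisfying \ref{A1}.
\end{lemma}

\begin{proof}
We use the balanced polar decomposition of \cite{AEK}. Put
\[
B=(\im M)^{-1/2}(\re M)(\im M)^{-1/2},\qquad g=(1+B^2)^{1/4}(\im M)^{1/2}.
\]
Since $B$ is block off-diagonal, $g=g_1\oplus g_2$. We have $M=g^*Wg$ with the unitary $W=(B+\ii)(1+B^2)^{-1/2}$. Let $\wt H_i=gH_ig^*$, and let $\wt\Sigma$ be the corresponding map. Then \eqref{eq:mde} reads $W^*+\wt\Sigma[W]=\wt H_0-\ii\eta gg^*$.

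The imaginary part of this equation gives $\wt\Sigma[\im W]<\im W$. So the self-adjoint, positivity preserving map $\wt\Sigma$ has norm at most one. Consequently $\sum\|\wt H_i\|^2=\Tr\wt\Sigma[1]\le2m$, and $\wt H_0=\re W+\wt\Sigma[\re W]$ is bounded. Also $|\Tr(M\Sigma[M])|=|\Tr(W\wt\Sigma[W])|\le2m$, so \eqref{eq:action} yields $|\det g|\gtrsim1$.

Let $\mu_1\ge\dots\ge\mu_m$ and $\mu_1'\ge\dots\ge\mu_m'$ be the singular values of $g_1$ and $g_2$. By \ref{A1} and compactness, $\max_{i\ge0}\|\Pi A_i\Pi'\|\gtrsim1$ for all nonzero orthogonal projections $\Pi,\Pi'$ whose ranks add up to at least $m$. The matrices $g_1A_ig_2^*$ are bounded, so $\mu_j\mu_l'\lesssim1$ whenever $j+l\ge m$. Together with $|\det g|\gtrsim1$ this gives $\mu_j\mu'_{m+1-j}\sim1$. Then $\mu_j\mu'_{m-j}\lesssim1$ gives $\mu_j\sim\mu_{j+1}$.

Thus $\mu_j\sim\mu_1$ and $\mu_j'\sim\mu_1^{-1}$ for all $j$. The two diagonal blocks of $\im W=(1+B^2)^{-1/2}$ have the same trace. Hence $\Tr v_1=\Tr v_2$ forces $\mu_1\sim1$.
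\end{proof}

\subsection{The limit $\eta\downarrow0$}

A \emph{limit point at $L$} is a limit of $M(L',\eta)$ along a sequence with $L'\to L$ and $\eta\downarrow0$. It is invertible and solves \eqref{eq:mde} with $\eta=0$. We write $M_y=\mtwo0{y^*}y0$.

\begin{lemma}\label{lem:limit}
Let $L$ satisfy \ref{A1} and \ref{A2}.
\begin{enumerate}[label=(\roman*)]
\item A limit point either has $\im M>0$ or equals $M_y$ for an admissible $y$.
\item If an admissible $y$ exists, then $M_y$ is the only limit point, and $1-\cT$ is invertible.
\item If $y$ is admissible and $\varrho(t)<1$, then $L(s)$ is invertible.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Put $F_i=MH_i$. For $\eta>0$ we have $\sum F_i(\im M)F_i^*=\im M-\eta MM^*$. So a limit point has $\varrho(F)\le1$, and the range of $\im M=v_1\oplus v_2$ is $F$-invariant. By \eqref{eq:jou} this range is invariant under $H_0^{-1}H_i=a_i^\dagger\oplus a_i$. Hence each $v_j$ is zero or invertible, and the two have equal traces. If $\im M=0$, then $F_i=y^*A_i^*\oplus yA_i$ and $y$ is admissible.

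(ii) Let $y$ and $y'$ be admissible. By Lemma~\ref{lem:schwarz}(i), a nonzero solution of $R=\sum y'A_iRA_iy$ would give a nonzero intertwiner of $y^*A^*$ and $y'A$, and hence of $a^\dagger$ and $a$. So there is no such solution. Since $y'-y$ solves this equation, $y'=y$. The substitution $R\mapsto Ry$ shows that $1-\cT$ is injective.

Suppose that a limit point has $\im M>0$. Then $M-M_y=\sum F_i(M-M_y)(M_yH_i)^*$ and $M-M_y\neq0$. Lemma~\ref{lem:schwarz}(i) applies with $w=\Sigma[\im M]=M^{-*}(\im M)M^{-1}$. It gives $C\ne0$ with $F_iC=C(y^*A_i^*\oplus yA_i)$. Hence $F$ has a nonzero invariant subspace of dimension at most $m$. This subspace is invariant under $a^\dagger\oplus a$, so it is $\C^m\oplus0$ or $0\oplus\C^m$. That is impossible, since the off-diagonal blocks of $F_i$ are $\ii v_1A_i$ and $\ii v_2A_i^*$.

(iii) Write $s_i=\ell_i+\ell_i^*$ with the creation operators on the full Fock space, so that $\ell_i^*\ell_j=\delta_{ij}$. By \eqref{eq:jou},
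\begin{equation}\label{eq:fock}
yL(s)=(1+\mathsf C)(1+\mathsf R),\qquad \mathsf C:=\sum t_i\otimes\ell_i^*,\qquad\mathsf R:=\sum t_i\otimes\ell_i .
\end{equation}
Both $\mathsf C$ and $\mathsf R$ have spectral radius $\varrho(t)^{1/2}$.
\end{proof}

\subsection{Normal form of the pencil at an edge point}\label{sec:gauge}

From now on we work under the assumptions of Theorem~\ref{thm:pencil}, and we shift $\zeta_0$ to $0$. By Lemma~\ref{lem:limit}, $L_0$ has an admissible $y$ with $\varrho(t)=1$. Since $1-\cT$ is invertible, $y$ extends to a holomorphic solution $y(\zeta)$ of \eqref{eq:red} for $L_\zeta$.

We replace $L_\zeta$ by $g(\zeta)^{-1}y(\zeta)L_\zeta\,g(\zeta)$, with $g$ holomorphic and invertible. This preserves \ref{A1}--\ref{A3} and the zeros of the determinant, and it changes $U$ by a harmonic function. Now
\[
L_\zeta=1+\sum t_i(\zeta)^2+\sum t_i(\zeta)x_i ,
\]
and $y=1$ solves \eqref{eq:red} for every small $\zeta$. We write $t_i,\dot t_i,\ddot t_i$ for the values and derivatives at zero. The maps $S$ and $\cT$ refer to $\zeta=0$ unless they carry an index. We can choose $g$ so that, for some $b>0$ and $\varrho_{10}\in\C$,
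\begin{equation}\label{eq:gauge}
S[b]=S^*[b]=b,\qquad\Tr b^2=1,\qquad\sum\dot t_ibt_i^*=\varrho_{10}\,b .
\end{equation}
Indeed, a constant $g$ turns the positive fixed points $b_2$ of $S$ and $b_1$ of $S^*$ into $g^{-1}b_2g^{-*}$ and $g^*b_1g$. These agree if $gg^*b_1gg^*=b_2$, which can be solved for $gg^*>0$. Afterwards, $g=\ee^{\zeta C}$ adds $(S-1)[Cb]$ to $\sum\dot t_ibt_i^*$, and $S-1$ maps onto $b^\perp$.

We define
\[
E(\zeta,\bar\omega):=\sum\Tr\big(b\,t_i(\zeta)\,b\,t_i(\omega)^*\big)-1=\varrho_{10}\zeta+\bar\varrho_{10}\bar\omega+\varrho_{20}\zeta^2+\bar\varrho_{20}\bar\omega^2+\varrho_{11}\zeta\bar\omega+\dots
\]
By \ref{A3}, $\dot t\ne0$, so $\varrho_{11}=\sum\Tr(b\dot t_ib\dot t_i^*)>0$. The function $\varrho(\zeta):=\varrho(t(\zeta))$ is real analytic. By \eqref{eq:gauge} the corresponding eigenvector of $S_\zeta$ is $b+O(|\zeta|^2)$. Hence
\begin{equation}\label{eq:rho}
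\varrho(\zeta)-1=E(\zeta,\bar\zeta)+O(|\zeta|^3).
\end{equation}
Finally we set
\[
r:=(1-\cT)^{-1}[b^2],\qquad\kappa:=2\re\Tr(b^2r)-\Tr b^4=\|r\|^2-\|\cT r\|^2 .
\]

\begin{lemma}\label{lem:kappa}
We have $\kappa>0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:schwarz}(ii), $\kappa\ge0$. If $\kappa=0$, then $C=rb^{-1}$ and $C'=\cT[r]b^{-1}$ satisfy $Ct_i=t_i^*C'$ and $C-C'=b$. Therefore
\[
CA_0=C+\sum t_i^*(C-b)t_i=C'+\sum t_i^{*2}C'=A_0^*C' .
\]
It follows that $C'a_i=a_i^\dagger C'$. Hence $C'=0$, and then $C=0$. This contradicts $C-C'=b$.
\end{proof}

\section{Properties of the Brown measure near the edge}\label{sec:brown}

\begin{proof}[Proof of Theorem~\ref{thm:brown} and of the first part of Theorem~\ref{thm:pencil}]
Consider the action
\[
\mathcal I(M)=\Tr(H_0M)-\tfrac12\Tr(M\Sigma[M])-\log|\det M|-2m .
\]
Solutions of \eqref{eq:mde} with $\eta=0$ are critical points of $\mathcal I$. By \eqref{eq:action}, $2U(\zeta)=\mathcal I(M)$ whenever $M$ is a subsequential limit of $M(L_\zeta,\eta)$ as $\eta\downarrow0$. In block form,
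\begin{align*}
\mathcal I&=2\re\mathcal I_0(y)+\Tr(v_1S_\zeta[v_2])-\log\det(1+y^{-1}v_2y^{-*}v_1),\\
\mathcal I_0(y)&:=\Tr(A_0y)-\tfrac12\Tr(y\cT_\zeta[y])-\log\det y-m .
\end{align*}
If $\varrho(\zeta)\le1$, then $y=1$ is admissible. In this case $U$ equals the harmonic function $U_0:=\re\mathcal I_0(1)=\frac12\re\sum\Tr t_i(\zeta)^2$.

Now let $\zeta$ be small with $\varrho(\zeta)>1$, and let $M$ be such a limit. By Lemma~\ref{lem:limit}(ii) at $\zeta=0$, $M$ is close to $M_1$. The only solution of \eqref{eq:red} near $1$ is $y=1$, and it is not admissible. Hence $v_1,v_2>0$.

Let $b_2(\zeta)$ and $b_1(\zeta)$ be analytic positive eigenvectors of $S_\zeta$ and $S_\zeta^*$, with $\Tr(b_1b_2)=1$ and $b_j(0)=b$. Write $v_j=\vartheta_j\wh v_j$ with $\Tr(\wh v_1b_2)=\Tr(b_1\wh v_2)=1$, and put $\theta=\vartheta_1\vartheta_2$. The imaginary part of \eqref{eq:mde} gives $\wh v_2=yS_\zeta[\wh v_2]y^*+\theta\,\wh v_2S_\zeta^*[\wh v_1]\wh v_2$, and similarly for $\wh v_1$. So $\wh v_j\to b$ as $\zeta\to0$. In these variables $\mathcal I=2\re\mathcal I_0(y)+\theta\mathcal J$, where
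\[
\mathcal J=\Tr(\wh v_1S_\zeta[\wh v_2])-\theta^{-1}\log\det(1+\theta y^{-1}\wh v_2y^{-*}\wh v_1)
\]
is analytic also at $\theta=0$.

Consider the equations $\nabla_y\mathcal I=0$ and $\nabla_{\wh v}\mathcal J=0$, where the second gradient is taken along the two normalisation slices. At $\theta=0$ they are solved by $y=1$ and $\wh v_j=b_j$. There the Jacobian is block triangular. It is invertible, because $1-\cT$ is invertible and $1$ is a simple eigenvalue of $S$. We insert the resulting analytic solution into $\mathcal I$ and obtain
\[
\mathcal I_{\rm red}(\zeta,\theta)=2U_0(\zeta)+\theta(\varrho(\zeta)-1)+\theta^2h(\zeta,\theta)
\]
with $h$ analytic. At $\zeta=0$ the first equation gives $y=1-\theta r+O(\theta^2)$. Moreover,
\[
\partial_\theta\mathcal I_{\rm red}=\Tr(\wh v_1S[\wh v_2])-\Tr\big[R(1+\theta R)^{-1}\big],\qquad R=y^{-1}\wh v_2y^{-*}\wh v_1 .
\]
Differentiating once more gives $2h(0,0)=\Tr b^4-2\re\Tr(b^2r)=-\kappa<0$.

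The matrix $M$ corresponds to a small $\theta$ with $\partial_\theta\mathcal I_{\rm red}=0$. By the implicit function theorem this $\theta$ is unique and equals $\varrho-1$ times an analytic function. The critical value is $2U_0+\frac12\beta^2$, where
\begin{equation}\label{eq:beta}
\beta(\zeta)=\big(\kappa^{-1/2}+O(|\zeta|)\big)\,(1-\varrho(\zeta))
\end{equation}
and the first factor is real analytic. Thus $U=U_0+\frac14\beta^2\mathbf 1(\beta<0)$. This function is $C^{1,1}$, and the formula for the density follows.

If $\partial\beta(0)=0$, then $\partial\bar\partial\beta(0)=-\varrho_{11}/\sqrt\kappa<0$ by \eqref{eq:rho}. The higher order Morse lemma of \cite{AK} states that a real analytic function with zero gradient and positive Laplacian at a point is, up to a constant, equal to $x^2$ or $x^2\pm y^K$ in suitable analytic coordinates. This proves (ii).

In both cases the density $\frac1\pi(|\partial\beta|^2+\beta\,\partial\bar\partial\beta)$ is positive on $\{\beta<0\}$ near zero, and the closure of this set is $\{\beta\le0\}$. Since $U$ is harmonic where $L_\zeta(s)$ is invertible, $\{\beta\le0\}$ lies in the spectrum. Lemma~\ref{lem:limit}(iii) gives the reverse inclusion. This proves (i).

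Let $\zeta_0\notin\mathcal E$ be a boundary point of $\spec P(s)$. Approaching it through resolvent points, with $\eta$ tending to zero fast enough, we obtain a limit point with $\im M=0$. By Lemma~\ref{lem:limit} it is the only limit point, so $\zeta_0$ is an edge point.

Finally, the singular edge points are the $\zeta\notin\mathcal E$ for which \eqref{eq:red} has a solution with $\varrho=1$ and $\partial\varrho=0$. By the Tarski--Seidenberg theorem they form a semialgebraic set, which has only finitely many isolated points. A singular boundary point has type $x^2\pm y^K$, so it is one of these isolated points.
\end{proof}

\section{Local eigenvalue statistics}\label{sec:local}

We keep the normal form of Section~\ref{sec:gauge}, fix $k$, and put $d=mk$ and $\bb=b\otimes1_k$. Let $\nu=1$ at a regular point, where $\varrho_{10}\ne0$, and $\nu=2$ at a singular point. By \eqref{eq:rho} and \eqref{eq:beta},
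\begin{equation}\label{eq:scale}
|\lambda|^\nu\sim N^{-1/2},\qquad\sqrt{N/\kappa}\;E(\lambda z,\overline{\lambda w})\to\se(z,\bar w).
\end{equation}
We also need the constant
\[
\Lambda:=\det\big((1-S)|_{b^\perp}\big)\,|\det(1-\cT)|>0 .
\]

We identify $\C^m\otimes\C^N$ with the $m\times N$ matrices, so that $A\otimes X_i$ acts by $v\mapsto AvX_i^T$. For $T\in M_k$ with small spectrum, the holomorphic functional calculus defines $A_i(T)\in M_m\otimes M_k$, with $A_i(T)=t_i(T)$ for $i\ge1$. For a $d\times N$ matrix $\bv$ we put
\[
L_T\bv:=A_0(T)\bv+\sum t_i(T)\bv X_i^T,\qquad Q:=\bv\bv^*,\qquad\Gamma:=\Tr_m(\bb Q)\in M_k .
\]
A pair $(\bv,T)$ with $L_T\bv=0$ and $\Gamma=1$ is called a \emph{frame}. The group $GL_k$ acts on solutions of $L_T\bv=0$ by $(\bv,T)\mapsto((1\otimes g)\bv,gTg^{-1})$, and $U(k)$ acts on frames. A row vector $\gamma\in\C^k$ acts on $\bv$ as $1_m\otimes\gamma$. The divided difference $(F(T)-F(\zeta))/(T-\zeta)$ of a holomorphic $F$ is denoted by $F[\zeta,T]$. When $Q>0$ we set $q=Q^{1/2}$ and
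\[
\wt t_i:=q^{-1}t_i(T)q,\qquad D:=\sum\wt t_i\wt t_i^{\,*}-1,\qquad Y_i:=q^{-1}\bv X_i^T\bv^*q^{-1},\qquad Z_i:=Y_i+\wt t_i+\wt t_i^{\,*}.
\]
Let $\mathcal O_k(\epsilon)$ be the set of frames for which $\|T\|$, $\|Q-\bb\|$ and all $\|Z_i\|$ are less than $\epsilon$.

\subsection{Localisation of the eigenvectors}

\begin{lemma}\label{lem:loc}
For every $\epsilon>0$ there is $\delta>0$ such that the following holds with probability $1-O(\ee^{-cN})$. Every frame with $\spec T\subset\{|\zeta|<\delta\}$ lies in $\mathcal O_k(\epsilon)$. Moreover, null vectors of $L_{\zeta_1}(X),\dots,L_{\zeta_k}(X)$ for distinct $|\zeta_j|<\delta$ are linearly independent.
\end{lemma}

\begin{proof}
\emph{Step 1: the limiting statement.} Let $\ell_i$ be isometries with orthogonal ranges on any Hilbert space $\mathcal H$, and put $s_i=\ell_i+\ell_i^*$. For $v,w\in\C^m\otimes\mathcal H$ let $vw^*\in M_m$ be the matrix of inner products of their components. Put $\|v\|_b^2=\Tr(bvv^*)$, and define $\mathsf C,\mathsf R$ by \eqref{eq:fock}. By \eqref{eq:gauge}, $\mathsf R$ is isometric for $\|\cdot\|_b$. We make two claims.
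\begin{enumerate}[label=(\alph*)]
\item If $L_0(s)v=0$, then $(1+\mathsf R)v=0$. In particular $\ell_i^*v=-t_iv$.
\item If $L_0(s)v_1=0$ and $L_0(s)v+\dot L_0(s)v_1=0$, then $v_1=0$.
\end{enumerate}
To prove both, assume that $(1+\mathsf R)v_1=0$ and $L_0(s)v+\dot L_0(s)v_1=0$. We allow $v_1=0$. Then
\begin{equation}\label{eq:w}
w:=(1+\mathsf R)v+\dot{\mathsf R}v_1\qquad\text{satisfies}\qquad(1+\mathsf C)w=0 .
\end{equation}
The operator $b^{-1/2}\mathsf Cb^{1/2}$ is the adjoint of an isometry, so its $(-1)$-eigenvectors are also eigenvectors of that isometry. For $u=b^{-1}w$ this gives $u=-\sum t_i^*\ell_iu$, and hence $\ell_i^*u=-t_i^*u$. It follows that $uu^*=S^*[uu^*]$, so $uu^*=c\,b$ with $c\ge0$. In the same way $v_1v_1^*=c_1b$ with $c_1\ge0$. Also $(1-\cT)[v_1u^*]=0$, so $v_1u^*=0$.

Multiplying the definition of $w$ in \eqref{eq:w} by $u^*$ and by $v_1^*$ gives
\[
(1-\cT)[vu^*]=c\,b^2,\qquad(1-S)[vv_1^*]=c_1\varrho_{10}\,b .
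\]
So $vu^*=c\,r$. Pairing the second equation with $b$ gives $c_1\varrho_{10}=0$, and then $vv_1^*\in\C b$. We now compare the two sides of $\|v-w\|_b^2=\|\mathsf Rv+\dot{\mathsf R}v_1\|_b^2$. The left side is $\|v\|_b^2-c\kappa$. The cross term on the right is $2\re\sum\Tr(bt_ivv_1^*\dot t_i^*)$. It vanishes, because either $v_1=0$ or $\varrho_{10}=0$. So the right side is $\|v\|_b^2+c_1\varrho_{11}$. As $\kappa>0$ and $\varrho_{11}>0$, we get $c=c_1=0$. Taking $v_1=0$ proves (a), and then (b) follows.

\emph{Step 2: compactness.} By \cite{HT} and Gaussian concentration, the operator norm of a fixed polynomial in $X$ exceeds that of the same polynomial in $s$ by a fixed positive amount with probability $O(\ee^{-cN})$. So, if the lemma were false, there would be a deterministic sequence of counterexamples $X$ with $\delta\to0$ and $\limsup\|p(X)\|_{\rm op}\le\|p(s)\|_{\rm op}$ for all polynomials $p$. The ultraproduct of this sequence is a representation of $C^*(s)$. After enlarging the Hilbert space, it extends to the $C^*$-algebra generated by the creation operators \cite[2.10.2]{Dix}. Thus Step~1 applies to ultralimits of bounded sequences of vectors.

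We first show by induction on $k$ that $T\to0$. By a unitary conjugation we may assume $T=\mtwo{T'}0\gamma\zeta$ and $\bv=\binom{\bv'}v$. Then $(\bv',T')$ is a frame, so $T'\to0$, and
\begin{equation}\label{eq:row}
L_\zeta v+\gamma\,L[\zeta,T']\bv'=0 .
\end{equation}
If $\|\gamma\|$ stayed away from zero, we could divide by $\|\gamma\|$ and pass to the limit. The limit $v_1$ of $\gamma\bv'/\|\gamma\|$ has $\|v_1\|_b=1$, which contradicts (b). Hence $T\to0$.

By (a), the $k$ components of $\lim\bv$ now satisfy $\ell_i^*v=-t_iv$. This gives $Q=S[Q]$ in the limit, so $Q\to\bb$. It also gives $\bv X_i^T\bv^*\to-t_i\bb-\bb t_i^*$, that is, $Z_i\to0$.

For the independence, suppose that a null vector of $L_\zeta$ equals $\gamma'\bv'$. Here $(\bv',T')$ is a frame spanned by independent null vectors at other points. Then \eqref{eq:row} holds with $v=0$ and $\gamma=\gamma'(\zeta-T')\ne0$. This again contradicts (b).
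\end{proof}

\subsection{A Gaussian integral}

In this subsection $\wt t_i$ is evaluated at $T=0$ and $Q=\bb$, so that $\sum\wt t_i\wt t_i^{\,*}=1$. We treat $D,Z_1,\dots,Z_n$ as independent Hermitian $d\times d$ matrices and put
\[
\mathcal L(D,Z):=\sum\wt t_iZ_i-D\in M_d,\qquad\phi_0:=\tfrac12\sum\|Z_i\|^2-\tfrac12\|D\|^2,\qquad
C_N:=\Big(\frac\pi{2N}\Big)^{d^2/2}\Big(\frac N{2\pi}\Big)^{nd^2/2}.
\]

\begin{lemma}\label{lem:gauss}
The map $\mathcal L$ is onto, and $\phi_0$ is positive definite on its kernel. The image of the measure $C_N\ee^{-N\phi_0}\delta(\mathcal L)\,\dd D\,\dd Z$ under $\mathsf E=\Tr_m(\bb^2D)$ has the density
\[
|\det(1-\cT)|^{-k^2}\Big(\frac N{2\pi\kappa}\Big)^{k^2/2}\exp\Big(-\frac N{2\kappa}\Tr\mathsf E^2\Big).
\]
\end{lemma}

\begin{proof}
On the kernel, $2\phi_0=\sum\|Z_i-\wt t_i^{\,*}D\|^2$. If this vanishes, then $\wt t_i^{\,*}D$ is Hermitian, so $\wt t_i^{\,*}D=D\wt t_i$. By \eqref{eq:jou} and \ref{A2} this forces $D=0$, and then $Z=0$.

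Let $\mathsf H$ be the Hessian of $\phi_0$, which satisfies $\mathsf H^2=1$. Let $\wt\cT[\xi]=\sum\wt t_i\xi\wt t_i$. With respect to the real pairing $\re\Tr(\xi\,\cdot)$ on $M_d$, the operator $\mathsf G=\mathcal L\mathsf H\mathcal L^T$ has the quadratic form
\[
\sum\|\re(\xi\wt t_i)\|^2-\|\re\xi\|^2=\tfrac12\re\Tr\big(\xi(\wt\cT-1)[\xi]\big).
\]
Hence $|\det\mathsf G|=2^{-2d^2}|\det(1-\cT)|^{2k^2}\ne0$, and $\mathcal L$ is onto.

By the standard formulas for a Gaussian restricted to a subspace, the total mass is
\[
C_N(2\pi/N)^{(n-1)d^2/2}|\det\mathsf G|^{-1/2}=|\det(1-\cT)|^{-k^2},
\]
and the covariance is $N^{-1}(\mathsf H-\mathsf H\mathcal L^T\mathsf G^{-1}\mathcal L\mathsf H)$. So for Hermitian $B$ the variance of $\Tr(BD)$ is
\[
N^{-1}\big(2\re\Tr(B(1-\wt\cT)^{-1}[B])-\|B\|^2\big).
\]
If $B=b^2\otimes\xi$, then $B$ commutes with $\bb^{1/2}$, and this variance equals $\kappa\|\xi\|^2/N$.
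\end{proof}

\subsection{The Kac--Rice formula}

At a frame, let $J$ be the determinant of the complex linear map
\[
(\bv',T')\mapsto\Big(\tfrac{\dd}{\dd u}L_{T+uT'}(\bv+u\bv')\big|_{u=0},\ \Tr_m(\bb\bv'\bv^*)\Big).
\]
By unitary invariance of the GUE we may take $\bv=(q,0)$ and $X_i^T=\mtwo{Y_i}{B_i}{B_i^*}{X_i'}$. The equation $L_T\bv=0$ then becomes
\begin{equation}\label{eq:constraint}
\sum\wt t_iB_i=0,\qquad\sum\wt t_iZ_i=D .
\end{equation}
Put $S_T[Q]=\sum t_i(T)Qt_i(T)^*$, so that $qDq=S_T[Q]-Q$. The condition $\Gamma=1$ says that $Q-\bb\in b^\perp\otimes M_k$. At $T=0$ the linearisation of $Q\mapsto D$ maps this space bijectively onto $\{\Tr_m(\bb^2D)=0\}$. By Lemma~\ref{lem:gauss}, $\mathcal L$ is onto and $\Tr_m(\bb^2D)$ is onto on its kernel. Hence $\mathcal L$ is still onto when $D$ is restricted to that subspace. So, for small $\epsilon$ and each fixed $T$, the map $(X,\bv)\mapsto(L_T\bv,\Gamma)$ is a submersion on $\mathcal O_k(\epsilon)$.

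We fix such an $\epsilon$, and we may decrease it below. By Sard's theorem, almost surely $J\ne0$ on $\mathcal O_k(\epsilon)$. For $k=1$, $J\ne0$ means that $T$ is a simple zero of $\det L_\zeta(X)$. If $(\bv,T)\in\mathcal O_k(\epsilon)$ and $\gamma T=\zeta\gamma$ with $\|\gamma\|=1$, then $(\gamma\bv,\zeta)\in\mathcal O_1(C\epsilon)$. So almost surely all eigenvalues of $T$ are simple zeros. They are then distinct, since a repeated eigenvalue would give two independent null vectors or a Jordan chain. Hence the $U(k)$-orbit of the frame is determined by $\spec T$.

Conversely, on the event of Lemma~\ref{lem:loc}, every set of $k$ zeros near the origin arises from such an orbit, and all these zeros are simple. Since the original family is rational in $\zeta$, there are only $O(N)$ zeros. The complementary event therefore contributes $O(N^k\ee^{-cN})$ to all expectations.

On a $GL_k$-orbit, the measure $|J|^2\delta(L_T\bv)\,\dd\bv\,\dd T$ agrees with Lebesgue measure $\dd g$ at the points $g\in U(k)$. So each orbit has mass
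\[
\omega_k:=\int_{M_k}\delta(gg^*-1)\,\dd g=\frac{\pi^{k(k+1)/2}}{2^{k(k-1)/2}\prod_{j<k}j!}
\]
with respect to $|J|^2\delta(L_T\bv)\delta(\Gamma-1)\,\dd\bv\,\dd T$. By the coarea formula, the expectation in Theorem~\ref{thm:main} equals
\begin{equation}\label{eq:KR}
\frac{k!}{\omega_k}\int_{M_k}f\big(\spec(T/\lambda)\big)\,\mathcal K(T)\,\dd T+o(1),\qquad
\mathcal K(T):=\int\delta(\Gamma-1)\,\E\big[\delta(L_T\bv)\,|J|^2\,\mathbf 1_{\mathcal O_k(\epsilon)}\big]\dd\bv .
\end{equation}

We make $\mathcal K$ explicit, using the following four facts.
\begin{itemize}
\item The image of $\dd\bv$ is $w_N\det Q^{N-d}\dd Q$. Integrating $\ee^{-N\Tr Q}$ by Laplace's method gives $w_N(N/\pi)^{dN}=(1+o(1))\ee^{Nd}(N/2\pi)^{d^2/2}$.
\item The last $N-d$ columns of $L_T\bv$ have density $\big((N/\pi)^d/\det S_T[Q]\big)^{N-d}$ at zero.
\item The first $d$ columns contribute $\det Q^{-d}\,\delta(\sum\wt t_iZ_i-D)$.
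\item Under \eqref{eq:constraint}, $\frac12\sum\|Y_i\|^2=\frac12\sum\|Z_i\|^2-\Tr D+d+\mathsf h$, where $\mathsf h:=\re\sum\Tr t_i(T)^2$.
\end{itemize}
Put $\phi:=\frac12\sum\|Z_i\|^2-\Tr(D-\log(1+D))$. Uniformly in $T$ we obtain
\begin{equation}\label{eq:K}
\mathcal K(T)=(1+o(1))\,C_N\int_{\mathcal O_k(\epsilon)}\delta(\Gamma-1)\,\delta\Big(\sum\wt t_iZ_i-D\Big)\frac{\det(1+D)^d}{\det Q^d}\,\ee^{-N\phi}\,\ee^{-N\mathsf h}\,\E|J|^2\,\dd Q\,\dd Z .
\end{equation}
The remaining expectation is over $X'$ and over $B$ conditioned on $\sum\wt t_iB_i=0$. Under this conditioning the columns of $B$ are independent Gaussian vectors. Hence
\[
\mathfrak m:=\|Q-\bb\|+\|D\|+\sum\|Z_i\|+\sum_{i,l}\big\|B_iB_l^*-\delta_{il}+\wt t_i^{\,*}(1+D)^{-1}\wt t_l\big\|
\]
has a last term that is $O(N^{-1/2})$ in every $L^p$.

\subsection{An integral over the unitary group}

Let $W\in M_p$ and $V=W-1$. For a polynomial $\mathsf p=\sum_\mu c_\mu V^\mu$ in the entries of $V$, put $\|\mathsf p\|_\sharp=\sum_\mu|c_\mu|N^{-|\mu|/4}$. We normalise the Haar measure on $U(p)$ so that it agrees with $\dd\Xi$ at the identity in the coordinates $W=\ee^{\ii\Xi}$.

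\begin{lemma}\label{lem:dual}
Let $\mathsf A,\st_i\in M_p$. Let $\mathsf a$ be a square matrix of fixed size, let $\mathsf u,\mathsf v$ be deterministic, and put $\mathsf p(W)=\det(\mathsf a-\mathsf u(W\otimes1)\mathsf v)$. Then, for large $N$,
\[
\E\det\mtwo{\mathsf a}{\mathsf u}{\mathsf v}{\mathsf A\otimes1+\sum\st_i\otimes X_i'}
=c_N\int_{U(p)}\frac{\mathsf p_N(W)}{\det W^{N-d}}\exp\Big(N\Tr(\mathsf AW)-\frac N2\sum\Tr(\st_iW)^2\Big)\dd W .
\]
Here $c_N=(1+o(1))\,\ee^{-Np}(N/2\pi)^{p^2/2}$, and $\mathsf p_N$ is a polynomial of bounded degree with $\|\mathsf p_N-\mathsf p\|_\sharp\lesssim N^{-1/2}\|\mathsf p\|_\sharp$.
\end{lemma}

\begin{proof}
Index the lower right block by pairs $ax$, with $a\le p$ and $x\le N-d$. The expectation is obtained by applying the exponential of
\[
\frac1{2N}\sum(\st_i)_{ab}(\st_i)_{ce}\,\partial_{ax,by}\,\partial_{cy,ex}
\]
to the determinant. Second derivatives of a determinant change sign when their column indices are exchanged. So on the determinant this operator agrees with $-\frac1{2N}\sum(\st_i)_{ab}(\st_i)_{ce}\,\partial_{ax,ex}\,\partial_{cy,by}$. Both operators have constant coefficients, so their exponentials agree as well.

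The second operator differentiates only along blocks of the form $K\otimes1$. For such a block the determinant is $\det K^{N-d}\,\mathsf p(K^{-1})$. The exponential of the operator multiplies $\ee^{N\Tr KW}$ by $\exp(-\frac N2\sum\Tr(\st_iW)^2)$. It therefore suffices to find $\mathsf p_N$ with
\begin{equation}\label{eq:fourier}
\det K^{N-d}\,\mathsf p(K^{-1})=c_N\int\mathsf p_N(W)\det W^{d-N}\,\ee^{N\Tr KW}\dd W .
\end{equation}

For $\mathsf p=\mathsf p_N=1$ this holds for unitary $K$ by invariance, and for all $K$ by analyticity. Laplace's method at $K=1$ gives $c_N$. Differentiating in $K$, we see that a polynomial $g$ in place of $\mathsf p_N$ produces a polynomial $\mathcal Qg$ in place of $\mathsf p$. Here $\mathcal Q1=1$ and
\[
\mathcal Q(V_{ab}g)=V_{ab}\mathcal Qg-\frac1N\Big(d\,W_{ab}+\sum_{c,e}W_{cb}W_{ae}\frac\partial{\partial W_{ce}}\Big)\mathcal Qg .
\]
So $\mathcal Q$ does not increase degrees. On polynomials of bounded degree the operator in brackets has $\sharp$-norm $O(N^{1/4})$, while $\|V_{ab}g\|_\sharp=N^{-1/4}\|g\|_\sharp$. Induction on the degree of a monomial gives $\|\mathcal Q-1\|_\sharp\lesssim N^{-1/2}$. We take $\mathsf p_N=\mathcal Q^{-1}\mathsf p$.
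\end{proof}

Take $T$ lower triangular with diagonal $\zeta_1,\dots,\zeta_k$. The map defining $J$ is then block triangular with respect to the $k$ components of $\bv'$ and the $k$ rows of $T'$. Hence $J=\prod_j\det\mathsf J_j$, where
\[
\mathsf J_j(v,\gamma)=\big(L_{\zeta_j}v+\gamma L[\zeta_j,T]\bv,\ \Tr_m(bv\bv^*)\big).
\]
Split $v=(\varphi,\varphi')$ into its first $d$ and its last $N-d$ columns. For $0\le i\le n$ put $\psi_i=A_i(\zeta_j)\varphi+\gamma A_i[\zeta_j,T]q$. Then $\mathsf J_j=\mtwo{\mathsf a_j}{\mathsf u_j}{\mathsf v_j}{L_{\zeta_j}(X')}$ with
\[
\mathsf a_j(\varphi,\gamma)=\Big(\psi_0+\sum\psi_iY_i,\ \Tr_m(b\varphi q)\Big),\qquad
\mathsf v_j(\varphi,\gamma)=\sum\psi_iB_i,\qquad
\mathsf u_j\varphi'=\Big(\sum t_i(\zeta_j)\varphi'B_i^*,\ 0\Big).
\]

We apply Lemma~\ref{lem:dual}, conditionally on $B$, to $\bigoplus\mathsf J_j\oplus\bigoplus\mathsf J_j^*$. Here $p=2d$, $\st_i=\bigoplus t_i(\zeta_j)\oplus\bigoplus t_i(\zeta_j)^*$ and $\mathsf A=1+\sum\st_i^2$. Since $\frac12\sum\Tr\st_i^2=\mathsf h$, we obtain
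\begin{gather}
\ee^{-N\mathsf h}\,\E_{X'}|J|^2=(1+o(1))\Big(\frac N{2\pi}\Big)^{2d^2}\int_{U(2d)}\mathsf p_N(W)\det W^d\,\ee^{N\Psi(W)}\dd W,\label{eq:F}\\
\Psi(W):=\Tr V-\log\det W-\tfrac12\sum\Tr(\st_iV)^2 .\notag
\end{gather}
Let $\mathsf a,\mathsf u,\mathsf v$ now denote the direct sums over $j$. Then $\mathsf p=\det\mathsf P$ with
\begin{equation}\label{eq:P}
\mathsf P=\mtwo{\mathsf a-\mathsf uW_{11}\mathsf v}{-\mathsf uW_{12}\mathsf u^*}{-\mathsf v^*W_{21}\mathsf v}{\mathsf a^*-\mathsf v^*W_{22}\mathsf u^*}.
\end{equation}
Near $W=1$ we use the coordinates
\[
W=\ee^{\ii(\Xi_0+\Xi)},\qquad\Xi_0=\mtwo0{b\otimes\Theta}{b\otimes\Theta^*}0,\qquad\Xi_{12}\in b^\perp\otimes M_k ,
\]
and we rescale by
\[
T=\lambda\wh T,\qquad\zeta_j=\lambda z_j,\qquad\Theta=(N\kappa)^{-1/4}\wh\Theta,\qquad\Xi=N^{-1/2}\wh\Xi .
\]
The $z_j$ are bounded, because $f$ has compact support.

\begin{lemma}[The exponent]\label{lem:exp}
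Outside any fixed neighbourhood of $W=1$ we have $\re\Psi\le-c$ for large $N$. In a small neighbourhood,
\[
N\re\Psi\le C-c\|\wh\Theta\|^4-c\|\wh\Xi\|^2 .
\]
Moreover, $N\Psi$ converges pointwise in the rescaled variables to a function $\Psi_\infty$ with
\[
(2\pi)^{-(2d^2-k^2)}\int\ee^{\Psi_\infty}\dd\wh\Xi=\Lambda^{-k^2}\exp\Big(\sum_{j,l}\se(z_j,\bar z_l)|\wh\Theta_{jl}|^2-\tfrac12\Tr(\wh\Theta\wh\Theta^*)^2\Big).
\]
\end{lemma}

\begin{proof}
Write $\mathsf T[R]=\sum\st_iR\st_i$, and let $\mathsf T_0$ be this map when all $\zeta_j=0$. It acts as $\cT$ and $\cT^*$ on the diagonal blocks, and as $S$ and $S^*$ on the off-diagonal blocks. By Lemma~\ref{lem:schwarz}(ii) it is a contraction. For unitary $W$ we have $\re\Tr V=-\frac12\|V\|^2$. So, when all $\zeta_j=0$,
\[
-2\re\Psi=\mathfrak q(V):=\|V\|^2+\re\Tr(V\mathsf T_0[V])\ge0 .
\]
For an arbitrary matrix $V$, $\mathfrak q(V)=0$ holds if and only if $\mathsf T_0[V]=-V^*$.

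\emph{Uniqueness of the maximum.} Suppose that $W$ is unitary and $\mathsf T_0[V]=-V^*=W^*V$. Then $W^{-1}+\mathsf T_0[W]=\mathsf A$, so $W$ solves \eqref{eq:red} for the pencil $\mathsf A+\sum\st_ix_i$. By Lemma~\ref{lem:schwarz}(ii), $C=V(\bb\oplus\bb)^{-1}$ satisfies $W\st_iC=C\st_i^*$. By \eqref{eq:jou}, $C$ intertwines $(a^\dagger\otimes1)\oplus(a\otimes1)$ with $(a\otimes1)\oplus(a^\dagger\otimes1)$. So the diagonal blocks of $C$ vanish, and those of the unitary $W$ are the identity. Hence $W=1$. The first claim follows by continuity in the $\zeta_j$.

\emph{The local bound.} Give $\Theta$ weight one and $\Xi$ weight two. Then $V=\ii\Xi_0+V_2+\dots$, with $V_2=\ii\Xi-\frac12\Xi_0^2$. Since $\mathsf T_0[\Xi_0]=\Xi_0$, the leading part of $\mathfrak q(V)$ is $\mathfrak q(V_2)$. If it vanishes, then
\[
(1-\mathsf T_0)[V_2]=V_2+V_2^*=-\Xi_0^2 .
\]
This gives $\Xi_{12}=0$ and $(V_2)_{11}=-r\otimes\Theta\Theta^*$. But $\mathsf T_0$ preserves the norm of $(V_2)_{11}$, whereas $\|\cT r\|<\|r\|$ by Lemma~\ref{lem:kappa}. So $\Theta=0$, and then $V_2=0$. By homogeneity, $\mathfrak q(V)\gtrsim\|\Theta\|^4+\|\Xi\|^2$ near $W=1$.

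Replacing $\mathsf T_0$ by $\mathsf T$ changes $\Psi$ by
\[
\sum E(\zeta_j,\bar\zeta_l)|\Theta_{jl}|^2+O\big(|\lambda|\,\|\Theta\|\,\|V'\|+|\lambda|\,\|V'\|^2\big),\qquad V':=V-\ii\Xi_0 .
\]
Together with \eqref{eq:scale} this proves the second claim.

\emph{The limit.} We have $\Psi=\frac12\Tr(V(1-\mathsf T)[V])-\frac13\Tr V^3+\frac14\Tr V^4+\dots$ The terms of order $1/N$ are
\[
\sum E(\zeta_j,\bar\zeta_l)|\Theta_{jl}|^2+\tfrac12\Tr\big(V_2(1-\mathsf T_0)[V_2]\big)+\Tr(\Xi_0^2V_2)+\tfrac14\Tr\Xi_0^4 .
\]
At a singular point there is also the term $-\ii\Tr(V_2\dot{\mathsf T}[\Xi_0])$, where $\dot{\mathsf T}$ is the part of $\mathsf T$ linear in the $\zeta_j$ and $\bar\zeta_j$. In that case $\sum\dot t_ibt_i^*=0$, so $\dot{\mathsf T}[\Xi_0]$ has only a $21$-block. The extra term is thus complex linear in $\Xi_{12}$. The weight $\exp(-N\Tr(\Xi_{12}^*(1-S)[\Xi_{12}]))$ is invariant under multiplication of $\Xi_{12}$ by a phase, so this term does not change the integral.

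The integral over $\Xi_{12}$ gives $\det((1-S)|_{b^\perp})^{-k^2}$. The two diagonal blocks give complex conjugate Gaussian determinants, whose product is $|\det(1-\cT)|^{-k^2}$. Their critical values add up to
\[
\big(-\re\Tr(b^2r)+\tfrac12\Tr b^4\big)\Tr(\Theta\Theta^*)^2=-\tfrac\kappa2\Tr(\Theta\Theta^*)^2 .
\]
The formula now follows from \eqref{eq:scale}.
\end{proof}

\begin{lemma}[The Jacobian]\label{lem:pre}
Put $\Upsilon_N=(N|\lambda|^2/\kappa)^{k^2}$. Then $\Upsilon_N\|\mathsf p\|_\sharp\lesssim(1+\|\wh T\|+\sqrt N\mathfrak m)^C$. If $\wh T,\wh\Theta,\wh\Xi$ are fixed and $\mathfrak m=O(N^{-1/2})$, then
\[
\Upsilon_N\,\mathsf p(W)\to\Lambda^{2k^2}\,\mathsf d(\wh T,\wh\Theta).
\]
\end{lemma}

\begin{proof}
\emph{A factorisation.} Up to errors $O(\mathfrak m)$ we may put $q=\bb^{1/2}$, $Y_i=-\wt t_i-\wt t_i^{\,*}$ and $B_iB_l^*=\delta_{il}-\wt t_i^{\,*}\wt t_l$. The product rule for divided differences, applied to $A_0=1+\sum t_i^2$, gives
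\[
\psi_0=\varphi+\sum t_i(\zeta_j)\psi_i+\sum\big(\psi_i-t_i(\zeta_j)\varphi\big)\wt t_i .
\]
Hence the first component of $(\mathsf a_j-\mathsf u_j\mathsf v_j)(\varphi,\gamma)$ equals
\[
\mathsf F\chi:=\chi-\sum t_i(\zeta_j)\,\chi\,\wt t_i,\qquad\text{where }\chi:=\varphi-\sum\psi_i\wt t_i^{\,*}.
\]
At $T=0$ the map $\mathsf F$ has determinant $\det(1-\cT)^k$. In terms of $\Phi=\varphi q$ we have
\begin{equation}\label{eq:chi}
\chi q=\Phi-\sum t_i(\zeta_j)\,\Phi\,t_i(T)^*-\gamma\sum t_i[\zeta_j,T]\,\bb\,t_i(T)^*,
\end{equation}
and the second component is $\Tr_m(b\Phi)$. At $T=0$ the right side of \eqref{eq:chi} is $(1-S)[\Phi]-\varrho_{10}\,b\otimes\gamma$.

Let $\mathsf P_0$ be the value of $\mathsf P$ at $T=0$, $W=1$ and $\mathfrak m=0$. Splitting $\Phi$ along $b$ and $b^\perp$ gives $\det\mathsf P_0=\Lambda^{2k^2}|\varrho_{10}|^{2k^2}$. At a regular point $\Upsilon_N=|\varrho_{10}|^{-2k^2}$, and both claims follow.

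\emph{The singular case.} Now $\varrho_{10}=0$ and $\Upsilon_N=(\varrho_{11}|\lambda|)^{-2k^2}\sim N^{k^2/2}$. For each $j$, the kernel of $\mathsf a_j-\mathsf u_j\mathsf v_j$ at the base point is the range of $\iota\gamma=(0,\gamma)$. Its range is the kernel of $\varpi(\chi,\gamma)=\Tr_m(b(\mathsf F^{-1}\chi)q)$. So $\mathsf P_0$ has corank $2k^2$. Every term in the expansion of $\det\mathsf P$ therefore has degree at least $2k^2$ in $\mathsf P'=\mathsf P-\mathsf P_0$. This gives the bound on $\|\mathsf p\|_\sharp$. It also gives
\[
\det\mathsf P=\Lambda^{2k^2}\det\big((\varpi\oplus\iota^*)\,\mathsf P'\,(\iota\oplus\varpi^*)\big)+O(\|\mathsf P'\|^{2k^2+1}).
\]

We compute this compression up to $O(N^{-1/2})$, writing the $k$ row vectors as one matrix $\gamma\in M_k$. By \eqref{eq:chi}, the upper left block is
\[
\gamma\mapsto-\varrho_{20}\big(\diag(\zeta_j)\gamma+\gamma T\big)-\varrho_{11}\gamma T^* .
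\]
This equals $-\varrho_{11}\bar\lambda\,\mathsf N\gamma$, with $\mathsf N$ formed from $\wh T$. The lower right block is its adjoint.

For the off-diagonal blocks we insert $W_{12}=\ii b\otimes\Theta$ and $W_{21}=\ii b\otimes\Theta^*$ into \eqref{eq:P}, and we evaluate the other factors at the base point. There, for any matrices $\psi_i$,
\[
\Big\|\sum\psi_iB_i\Big\|_b^2=\sum\|\psi_i\|_b^2-\Big\|\sum\psi_i\wt t_i^{\,*}\Big\|_b^2 .
\]
For $\mathsf v\iota\gamma$ we have $\psi_i=\dot t_ib^{1/2}\otimes\gamma$, and the second term vanishes by \eqref{eq:gauge}. So $\iota^*\mathsf v^*b\,\mathsf v\iota=\varrho_{11}$.

Next, $\varpi^*\gamma=(\upsilon\otimes\gamma,0)$, where $\upsilon\in M_m$ solves $\upsilon-\sum t_i^*\upsilon\,\wt t_i^{\,*}=b^{3/2}$. The solution is $\upsilon=r^*b^{-1/2}$. For $\mathsf u^*\varpi^*\gamma$ we have $\psi_i=t_i^*\upsilon\otimes\gamma$. Hence
\[
\varpi\,\mathsf u\,b\,\mathsf u^*\varpi^*=\|\upsilon\|_b^2-\|\upsilon-b^{3/2}\|_b^2=\kappa .
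\]
The off-diagonal blocks are therefore $-\ii\kappa\Theta$ and $-\ii\varrho_{11}\Theta^*$. Since $\kappa\varrho_{11}(N\kappa)^{-1/2}=\varrho_{11}^2|\lambda|^2$, the compression has determinant $(\varrho_{11}|\lambda|)^{2k^2}(\mathsf d(\wh T,\wh\Theta)+o(1))$.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:main} and~\ref{thm:pencil}}

\emph{The unitary integral.} We combine \eqref{eq:F} with Lemmas~\ref{lem:dual}--\ref{lem:pre} and use dominated convergence. Note that $\dd\Xi_0=2^{k^2}\dd\Theta$. If $\wh T$, $\sqrt N(Q-\bb)$ and $\sqrt NZ$ converge, we obtain
\begin{equation}\label{eq:Flim}
\Big(\frac N\kappa\Big)^{k^2/2}|\lambda|^{2k^2}\ee^{-N\mathsf h}\,\E|J|^2\to\frac{\Lambda^{k^2}}{\pi^{k^2}}\int\mathsf d(\wh T,\wh\Theta)\exp\Big(\sum\se(z_j,\bar z_l)|\wh\Theta_{jl}|^2-\tfrac12\Tr(\wh\Theta\wh\Theta^*)^2\Big)\dd\wh\Theta .
\end{equation}
On all of $\mathcal O_k(\epsilon)$ the left side is bounded by a fixed polynomial in these rescaled variables.

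\emph{Domination in \eqref{eq:K}.} The positivity in Lemma~\ref{lem:gauss} is stable under small changes of $\wt t$. So for small $\epsilon$ we have $\phi\gtrsim\|D\|^2+\sum\|Z_i\|^2$ on the constraint set. Put $\Omega=S_T[\bb]-\bb$. By \eqref{eq:gauge}, $\|\Omega\|\lesssim\|T\|^\nu$, and $\Tr_m(\bb\Omega)=E(T,T^*)$. From
\begin{equation}\label{eq:D}
qDq=(S-1)[Q-\bb]+\Omega+O\big(\|T\|\,\|Q-\bb\|\big)
\end{equation}
we get $\|Q-\bb\|\lesssim\|D\|+\|T\|^\nu$ and $\|E(T,T^*)\|\lesssim\|D\|+\|T\|^{\nu+1}$.

At a regular point,
\[
\|\varrho_{10}T+\bar\varrho_{10}T^*\|^2=2|\varrho_{10}|^2\|T\|^2+2\re\Big(\varrho_{10}^2\sum\zeta_j^2\Big).
\]
At a singular point,
\[
\Tr E(T,T^*)=\varrho_{11}\|T\|^2+2\re\Big(\varrho_{20}\sum\zeta_j^2\Big)+O(\|T\|^3).
\]
In both cases, for small $\epsilon$, this yields $\|T\|^\nu\lesssim\|D\|+N^{-1/2}$. Altogether,
\[
N\phi\ge c\Big(\|\wh T\|^{2\nu}+N\|Q-\bb\|^2+N\sum\|Z_i\|^2\Big)-C .
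\]

\emph{The limit of \eqref{eq:K}.} By the submersion property, the constraint set in the variables $(Q-\bb,Z)$ is a graph over a fixed linear space. Its Leray measure has a bounded continuous density there. We rescale these variables by $\sqrt N$ and use dominated convergence. In the limit $\phi$ becomes $\phi_0$, and \eqref{eq:D} becomes affine.

We change variables from $Q$ to $qDq$, which gives the factor $\det((1-S)|_{b^\perp})^{-k^2}$. We then change to $D$, which gives $\det\bb^d$ and cancels $\det Q^{-d}$. The condition $\Gamma=1$ becomes $\Tr_m(\bb^2D)=E(T,T^*)$. By Lemma~\ref{lem:gauss} and \eqref{eq:scale}, the integral \eqref{eq:K} without the factor $\ee^{-N\mathsf h}\E|J|^2$ is asymptotic to
\[
\Lambda^{-k^2}\Big(\frac N{2\pi\kappa}\Big)^{k^2/2}\exp\Big(-\tfrac12\Tr\se(\wh T,\wh T^*)^2\Big).
\]
Multiplying by \eqref{eq:Flim}, we see that all factors of $\Lambda$ and $\kappa$ cancel. Thus $|\lambda|^{2k^2}\mathcal K(\lambda\wh T)$ converges to $(2\pi^3)^{-k^2/2}$ times the $\Theta$-integral in \eqref{eq:limit}. By the bounds above, the convergence is dominated in $\wh T$.

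\emph{Conclusion.} The function $\mathcal K$ is unitarily invariant. The Schur decomposition turns $\dd\wh T$ on $M_k$ into
\[
\frac{\pi^{k(k-1)/2}}{\prod_{j\le k}j!}\prod_{j<l}|z_j-z_l|^2
\]
times Lebesgue measure on the lower triangular matrices. Inserting this and the value of $\omega_k$ into \eqref{eq:KR} gives $\int fp^{(k)}$, with the constant in \eqref{eq:limit}.

At a regular point this limit does not depend on the pencil. In particular it is the limit for $L_\zeta=\zeta-(x_1+\ii x_2)/\sqrt2$ at $\zeta_0=1$. That is the Ginibre ensemble, with $\lambda=N^{-1/2}$, and its edge correlation functions converge to $\det(K(z_j,z_l))$ \cite{FH,BS}. This proves Theorem~\ref{thm:pencil}. Theorem~\ref{thm:main} follows by Lemma~\ref{lem:lin}. \qed

\end{document}
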